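\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\N}{\mathcal N}
\newcommand{\B}{\mathcal B}
\newcommand{\G}{\mathcal G}
\newcommand{\PP}{\mathcal P}
\newcommand{\s}{\mathfrak s}
\newcommand{\old}{\mathrm{old}}
\newcommand{\new}{\mathrm{new}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Dead cores in a Pucci type segregation problem]{Dead cores and large singular sets in a Pucci type segregation problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the singular set of the interface in the two-phase segregation problem for Pucci type operators, that is, extremal operators invariant under rotations. For the Laplacian this set has codimension at least two and the populations fill the domain. We show that in high dimensions both properties fail for Pucci type operators arbitrarily close to the Laplacian. We construct a solution that vanishes in an open set, whose singular set is a hypersurface, and whose interface has infinite area near every singular point. The construction also disproves unique continuation for a single concave, homogeneous, uniformly elliptic equation depending only on the eigenvalues of the Hessian.
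\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the singularities of the interface between two strongly competing populations with nonlinear diffusion. Quitalo \cite{Q} considered the system
\[
\mathcal M^-(D^2u_i^\epsilon)=\frac1\epsilon u_1^\epsilon u_2^\epsilon\quad\text{in }\Omega\subset\R^n,\qquad i=1,2,
\]
where $\mathcal M^\pm$ denote Pucci's operators, and proved that the densities segregate as $\epsilon\to0$. The difference $U$ of the limit densities solves
\begin{equation}\label{P}
\begin{cases}
\F^-(D^2U)=0&\text{in }\{U>0\},\\
\F^+(D^2U)=0&\text{in }\{U<0\},\\
\F^-(D^2U)\le0\le\F^+(D^2U)&\text{in }\Omega,
\end{cases}
\end{equation}
with $\F^\pm=\mathcal M^\pm$. Caffarelli, Patrizi, Quitalo and Torres \cite{CPQT} studied \eqref{P} for the rotation invariant extremal operators recalled in Section \ref{ops}. They call a point of
\[
\Gamma:=\partial\{U>0\}\cap\Omega
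\]
regular if $|U|$ grows at least linearly there, and singular otherwise. They prove that the regular points form an open subset of $\Gamma$ of class $C^{1,\alpha}$.

This leaves open how large the singular set can be. With linear diffusion, and any number of populations, the common zero set has empty interior and the singular set has dimension at most $n-2$; see \cite{CTV,CL,CKL,TT}. The main tool is Almgren's frequency formula, which is not available for \eqref{P}. The question was raised recently by Casey, Mihaila, Soria-Carro and Torres-Latorre \cite{CMST}, who extended \cite{CPQT} to the parabolic setting. They point out that even for a single equation $F(D^2U)=0$ it is not known whether $\{U=|\nabla U|=0\}$ is lower dimensional. Armstrong and Silvestre \cite{AS} proved unique continuation when $F$ is $C^{1,1}$ near the origin; see \cite{BG} for the parabolic case. As they observe, this hypothesis excludes every nonlinear homogeneous operator.

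We show that in high dimensions the answer is negative, even within the class of \cite{CPQT}. A nontrivial solution of \eqref{P} can vanish in an open set, and its singular set can be a hypersurface. Unique continuation also fails for the single equation $\F^-(D^2U)=0$. Our operators are constructed for the purpose, and the questions remain open for $\mathcal M^\pm$ themselves.

We now describe the strategy. As in the linear counterexamples of Pli\'s \cite{Pl} and Miller \cite{Mi} (see also \cite{KLP}), the solution oscillates faster and faster as it approaches the dead core. In those examples the coefficients are chosen, point by point, so as to raise the frequency. This is not possible here. The operator sees only the $n$ eigenvalues of the Hessian, so it cannot be fitted to a general function of $n$ variables. The frequency has to be raised by the equation itself.

We first design an equation with two periodic, exponentially decaying solutions, which we call patterns, such that each is overtaken by a slightly finer copy of the other. Cyclic replacement of patterns, without the change of scale, is familiar in convection \cite{KL}. We then construct the two transitions as exact solutions on a cylinder, treating the axial variable as time in the spirit of \cite{Ki,Mie}. The usual reduction theorems do not apply, since the equation is discontinuous across the interface and the cross sections of the interface change topology. Infinitely many transitions fit in a bounded interval, with an error that vanishes to infinite order.

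Finally we absorb the error into the operator. Building an operator from the Hessians of a given function is an idea of Nadirashvili and Vl\u{a}du\c{t} \cite{NV}. To use it we compose our function with the singular values of a large matrix. This creates many small eigenvalues in the Hessian, and these determine the point at which the error is to be evaluated.

\subsection{Organization of the paper}
Section \ref{ops} defines the operators, Section \ref{main} states the results, and Section \ref{back} recalls some linear theory. The nonlinearity is designed in Section \ref{avg}. The transitions are constructed in Section \ref{trans} and joined in Section \ref{glue}. Section \ref{read} shows how to recover a point from eigenvalues, and Section \ref{proofs} proves the theorems. A local regularity lemma is proved in the Appendix.

\section{The operators $\F^-$ and $\F^+$. Notation}\label{ops}

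Let $\mathcal S_n$ be the space of symmetric $n\times n$ matrices, with $M:N=\tr(MN)$ and $|M|^2=M:M$. \emph{Invariant} means invariant under orthogonal conjugation, and \emph{homogeneous} means positively homogeneous of degree one. We say that
\[
\F^-(M)=\inf_{A\in\mathcal A}\tr(AM),\qquad \F^+(M)=\sup_{A\in\mathcal A}\tr(AM)=-\F^-(-M)
\]
are \emph{of Pucci type with constants $\lambda,\Lambda$} if $\mathcal A$ is an invariant subset of $\{\lambda I_n\le A\le\Lambda I_n\}$ containing $I_n$. This is the class of \cite{CPQT}, with the extra requirement that both populations use the same set $\mathcal A$.

For a homogeneous function $\Xi$, smooth away from $0$, let $\|\Xi\|$ be the largest operator norm of $D^l\Xi(M)$ for $l\le2$ and $|M|=1$.

\begin{lem}\label{adm}
If $\Xi$ is invariant, $\|\Xi\|\le1$ and $0<\kappa<1/2$, then $\F^-(M)=\tr M-\kappa(|M|+\Xi(M))$ is of Pucci type with constants $1-2\kappa$, $1+2\kappa$.
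\end{lem}

\begin{proof}
At $|M|=1$, the Hessians of $|\cdot|$ and $\Xi$ annihilate $M$, and the first is the identity on $M^\perp$. So $\Phi=|\cdot|+\Xi$ is convex, nonnegative and $2$-Lipschitz. Take $\mathcal A=I_n-\kappa\,\partial\Phi(0)$.
\end{proof}

Most of the paper concerns the model equation
\begin{equation}\label{model}
\Delta u=\kappa\,\N(u,D^2u),\qquad \N(u,M):=\s(u)|M|+\Psi(M).
\end{equation}
Here $\Psi$ is odd, homogeneous and invariant. It is defined on symmetric matrices of all sizes, with $\Psi(M\oplus0)=\Psi(M)$. The choice $\s=\sgn$ corresponds to \eqref{P}, and $\s\equiv1$ to a single equation. We treat them together.

\subsection{Notation}
We write $\E$ for the mean over a torus, $A\approx B$ for $cA\le B\le CA$, and $O(h^\infty)$ for a quantity that is $O(h^K)$ for every $K$. A function is \emph{piecewise smooth} if it is smooth up to the interface from either side, the interface being a smooth hypersurface. Its derivatives are then taken on each side separately. When $\s\equiv1$ there is no interface, and piecewise smooth means smooth.

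We parametrize perturbations in a way that moves the interface. Let $u$ be $C^1$ and piecewise smooth, with all derivatives $O(W)$ for a positive weight $W$. A \emph{frame} for $u$ is a smooth vector field $\zeta$ and a smooth function $\beta$, bounded with all their derivatives, such that $\beta u-\zeta\cdot\nabla u\ge cW$. For $v$ small in $C^1$, define $u[v]$ by
\begin{equation}\label{graph}
u[v]\big(x+v(x)\zeta(x)\big)=\big(1+\beta(x)v(x)\big)u(x).
\end{equation}
The sign of $u[v]$ at the displaced point does not depend on $v$. By the implicit function theorem, every function $C^1$-close to $u$, relative to $W$, is $u[v]$ for a unique small $v\in C^1$, and $v$ inherits its Sobolev or piecewise regularity.

\section{Main results}\label{main}

\begin{thm}\label{T1}
There is $n_0$ with the following property. For every $n\ge n_0$ and $0<\lambda<1<\Lambda$ there are operators $\F^\pm\in C^\infty(\mathcal S_n\setminus\{0\})$ of Pucci type with constants $\lambda,\Lambda$, a ball $\Omega\subset\R^n$, an analytic hypersurface $\Sigma$ through its center, and a viscosity solution $U\in C^{1,1}(\overline\Omega)$ of \eqref{P} with $U^\pm\not\equiv0$, such that:
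\begin{itemize}
\item[(i)] $U\equiv0$ on one side of $\Sigma$;
\item[(ii)] the set of singular points of $\Gamma$ is $\Sigma\cap\Omega$;
\item[(iii)] $\mathcal H^{n-1}(\Gamma\cap B)=\infty$ for every ball $B$ centered on $\Sigma\cap\Omega$.
\end{itemize}
\end{thm}

\begin{thm}\label{T2}
For the same $n,\lambda,\Lambda$ there are an operator $\F^-\in C^\infty(\mathcal S_n\setminus\{0\})$ of Pucci type with constants $\lambda,\Lambda$ and a $C^\infty$ solution $U\not\equiv0$ of $\F^-(D^2U)=0$ in a ball, which vanishes in a nonempty open set.
\end{thm}

These functions are also stationary solutions of the parabolic problems in \cite{CMST}. The number $n_0$ comes from a limiting argument and we do not estimate it. Both theorems are proved in Section \ref{proofs}.

\section{Background: linear estimates}\label{back}

We use two facts on exponential dichotomies \cite{Co,Pa}. Let $B(s)$ be a continuous matrix function on $\R$ with limits $B_\pm$ at $\pm\infty$.

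\begin{itemize}
\item[(D1)] Suppose that no eigenvalue of $B_+$ has real part $-\sigma$. The solutions of $\dot z=Bz$ that are $O(e^{-\sigma s})$ at $+\infty$ form a space whose dimension is the number of eigenvalues with real part less than $-\sigma$. This persists under small bounded perturbations of $B$, and the space of initial values depends analytically on the perturbation. The same holds, with signs reversed, at $-\infty$.
\item[(D2)] Let $E_\pm$ be the initial values of the solutions that decay exponentially at $\pm\infty$. If $E_++E_-$ is the whole space, then $d/ds-B$ has a bounded right inverse on $e^{-\sigma|s|}L^\infty$ for every small $\sigma>0$.
\end{itemize}

Besides the Calder\'on--Zygmund estimates \cite{GT}, we use the Schauder estimate for transmission problems \cite{LU}.

\begin{itemize}
\item[(S)] Let $w$ be continuous and $\Delta w=f_0+f_1\,dS$ in $B_1$, where $dS$ is the area measure of a smooth graph. The piecewise $C^{2,1/2}$ norm of $w$ in $B_{1/2}$ is controlled by $\sup|w|$, the piecewise $C^{1/2}$ norm of $f_0$, and the $C^{1,1/2}$ norm of $f_1$.
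\end{itemize}

\section{Competition between two patterns}\label{avg}

Let $m$ be odd, $d=4m$, and $0<\gamma<1/\sqrt3$. Split $\R^d$ into $m$ orthogonal blocks $\R^4$. In each block take unit vectors $\xi_0,\dots,\xi_3$ with $\xi_1,\xi_2,\xi_3$ orthonormal and $\xi_0\cdot\xi_j=\gamma$ for $j=1,2,3$. Their Gram determinant is $1-3\gamma^2$. Let $I$ index the $m$ vectors of type $\xi_0$ and $J$ the other $3m$. Both families are orthonormal.

For $(a,b)\ne0$ put $a_j=a$ on $I$ and $a_j=b$ on $J$. Let $e$ be the direction of an extra variable $\tau$. At $\tau=0$, the harmonic function $e^{-\tau}\sum a_j\cos\theta_j$, with $\theta_j=\xi_j\cdot y$, has value and Hessian
\begin{gather*}
\phi=\sum a_j\cos\theta_j,\qquad M=\sum a_jK_j(\theta_j),\\
K_j(\theta)=\cos\theta\,(e\otimes e-\xi_j\otimes\xi_j)+\sin\theta\,(\xi_j\otimes e+e\otimes\xi_j).
\end{gather*}
The matrix $M$ never vanishes, since the $\xi_j$ are independent. Since $|I|$ and $|J|$ are odd,
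\begin{equation}\label{crit}
\phi=|\nabla\phi|=0\quad\text{only if}\quad \theta\in\{0,\pi\}^d\ \text{ and }\ (3m)^{-1}\le|b/a|\le3m .
\end{equation}
These critical points are nondegenerate. Hence, with $\delta_0$ the Dirac mass, $\delta_0(\phi)\,d\theta$ is a finite measure depending weakly continuously on $(a,b)$. Write $\s'=2\delta_0$ or $\s'=0$ according to the case. Integration by parts gives $\E[\N(\phi,M)\cos\theta_j]=a_jg_j$, where
\begin{equation}\label{g}
g_j=\E\big[\s'(\phi)|M|\sin^2\theta_j-\N_M(\phi,M):K_j'(\theta_j)\sin\theta_j\big].
\end{equation}
By symmetry $g_j$ takes one value $g_I$ on $I$ and one value $g_J$ on $J$. These are continuous functions of the direction of $(a,b)$, even in $a$ and in $b$. To first order, $\kappa g_j$ is the additional decay rate that \eqref{model} imposes on the $j$-th mode.

\begin{prop}\label{design}
There are an odd $m$, irrational $\gamma_1,\gamma_2$, and $\Psi$ as in \eqref{model} with $\|\Psi\|\le1/2$ in every dimension, such that, for both choices of $\s$ and all $(a,b)\neq0$,
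\[
g_I>g_J\quad\text{if }\gamma=\gamma_1,\qquad g_I<g_J\quad\text{if }\gamma=\gamma_2.
\]
\end{prop}

\begin{proof}
Take $\gamma_1^2=2/7$ and $\gamma_2$ irrational with $0<1-3\gamma_2^2<7^{-3}$. We say that a quantity has the \emph{right sign} if it is positive for $\gamma_1$ and negative for $\gamma_2$. We may assume $a,b\ge0$.

\step{Step 1: One block.}
Let $H=-\sum_{j=0}^3a_j\cos\theta_j\,\xi_j\otimes\xi_j$ and $\mathsf m_l=\E\tr H^{2l}$, so that $2\mathsf m_1=a^2+3b^2$. Let $\mathcal K$ be the compact space of triples $(\gamma,a,b)$ with $\gamma\in\{\gamma_1,\gamma_2\}$ and $1\le\mathsf m_1\le2$, where the two values of $\gamma$ are identified when $ab=0$.

We claim that the moments $\mathsf m_l$ separate the points of $\mathcal K$. With $x=a^2/(2\mathsf m_1)$,
\[
\frac{\mathsf m_2}{4\mathsf m_1^2}=\frac38x^2+\frac18(1-x)^2+\Big(\gamma^2+\frac{\gamma^4}2\Big)x(1-x).
\]
The derivative of this function lies in $[1/14,1/2]$, and its values at $0$ and $1$ do not depend on $\gamma$. So $\mathsf m_1,\mathsf m_2$ determine $(a,b)$ for each $\gamma$. Moreover, if $(\gamma_1,a,b)$ and $(\gamma_2,a',b')$ have the same moments, then $a'\le\sqrt7a$ and $b'\le\sqrt7b$. The moments also determine the mean eigenvalue distribution of $H$, which is symmetric, and hence determine
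\[
\E\log|\det H|=\log\big(ab^3(1-3\gamma^2)/16\big).
\]
Thus $ab^3/7=a'b'^3(1-3\gamma_2^2)$. By the choice of $\gamma_2$ this forces $ab=0$, and the claim follows.

For $f(x)=p_3x^3+p_5x^5$ set
\[
\ell(f)=\E\big[\sin^2\theta_1\ \xi_1\cdot f'(H)\xi_1-\sin^2\theta_0\ \xi_0\cdot f'(H)\xi_0\big].
\]
At each point of $\mathcal K$ some $f$ gives $\ell(f)$ the right sign. If $ab\ne0$ this follows from
\[
8\,\ell(x^3/3)=-(1-2\gamma^2)a^2-(6\gamma^2-1)b^2<0.
\]
If $ab=0$, one $f$ must serve for both values of $\gamma$. By scaling, consider $(a,b)=(1,0)$ and $(0,1)$. There $\ell(f)$ equals $\gamma^2B/2-A$ and $A-3\gamma^2B/2$ respectively, with $A=\E[\sin^2\theta f'(\cos\theta)]$ and $B=\E f'(\cos\theta)$. The pair $(A,B)$ is $(1/8,1/2)$ for $f'=x^2$ and $(1/16,3/8)$ for $f'=x^4$. So it can be prescribed freely, which suffices.

The sign conditions are open and convex in $(p_3,p_5)$. By a partition of unity and the Stone--Weierstrass theorem, they hold on all of $\mathcal K$ with $p_3,p_5$ polynomials in finitely many moments $\mathsf m=(\mathsf m_1,\mathsf m_2,\dots)$. Multiply these by a smooth nonnegative function of $\mathsf m_1$ that is positive exactly on $(1,2)$. Then
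\[
\mathcal D(\gamma,a,b):=p_3(\mathsf m)\ell(x^3)+p_5(\mathsf m)\ell(x^5)
\]
has the right sign if $1<\mathsf m_1<2$ and vanishes otherwise.

\step{Step 2: Definition of $\Psi$.}
Take $f_l\in C_c^\infty(\R)$ equal to $x^l$ on $[-10,10]$ and of the same parity. Take a smooth $\chi\ge0$, positive exactly on $(1,20)$. Put $Y_l(M)=m^{-1}\tr f_{2l}(M)$ and
\[
\Psi_0(M)=\frac1{\sqrt m}\int_0^\infty\chi\Big(\frac{|M|^2}{mr^2}\Big)\sum_{l=3,5}p_l\big(Y(M/r)\big)\tr f_l(M/r)\,dr.
\]
This function is odd, homogeneous, invariant, smooth away from $0$, and unchanged by adding zero eigenvalues.

The gradient of $\tr f(N)$ is $f'(N)$, which is Lipschitz in $N$ with constant $\sup|f''|$. So for $|N|^2\approx m$ and $i\le2$, the $i$-th derivative of $\tr f_l(N)$ is $O(m^{1-i/2})$, and that of $\chi(|N|^2/m)p_l(Y(N))$ is $O(m^{-i/2})$. It follows that $\|\Psi_0\|\le C_1$, with $C_1$ independent of $m$ and of the dimension. We set $\Psi=\Psi_0/(2C_1)$.

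\step{Step 3: The contribution of $\Psi$.}
Let $S$ and $Z$ be the average over $I$ minus the average over $J$ of $\sin^2\theta_j$ and of $K_j'\sin\theta_j$, respectively. By \eqref{g},
\begin{equation}\label{split}
g_I-g_J=-\E[D\Psi(M):Z]+\E\Big[\s'(\phi)|M|S-\s(\phi)\frac{M:Z}{|M|}\Big].
\end{equation}
It suffices to show that $\sqrt m(g_I-g_J)$ has a limit of the right sign along any sequence with $m\to\infty$, $\mathsf m_1=1$ and $(a,b)$ convergent.

The blocks are independent and identically distributed, and $\E|Z|^2\le C/m$. The variable $\phi/\sqrt m$ converges in law to a standard Gaussian $\mathsf g$. Also $|M|^2=\phi^2+Q$, where $Q$ is a sum of one term for each block, $Q\approx m$ and $\E Q=3m$.

Now let $H$ be the direct sum of the $m$ matrices of Step 1 and a zero entry. Then $M-H$ has rank at most two. For $f\in C_c^\infty$, interlacing gives $\tr f(M/r)-\tr f(H/r)=O(1)$. Moreover $|f'(M/r)-f'(H/r)|=o(\sqrt m)$. To see this, approximate $f'$ uniformly by bounded rational functions, for which the difference has bounded rank. On the support of the integrand we have $r^2\ge3/20-o(1)$ in probability, so the eigenvalues of $H/r$ lie in $[-10,10]$. The law of large numbers gives, in probability and locally uniformly in $r$,
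\[
Y(M/r)\to\mathsf m,\qquad m^{-1}\tr f_l(M/r)\to0,\qquad -f_l'(M/r):Z\to\ell(x^l)\quad(l=3,5),
\]
with the limits evaluated at $(a/r,b/r)$. By the second limit, the terms of $D\Psi_0$ in which the derivative falls on $\chi p_l$ are negligible. Since $\sqrt m\,D\Psi_0:Z$ is bounded in $L^2$,
\[
-\sqrt m\,\E[D\Psi_0(M):Z]\to\E\int_0^\infty\chi\Big(\frac{3+\mathsf g^2}{r^2}\Big)\mathcal D\Big(\gamma,\frac ar,\frac br\Big)\frac{dr}r .
\]
This has the right sign.

\step{Step 4: The last term of \eqref{split} is $o(m^{-1/2})$.}
Adding $\pi$ to all the phases changes the sign of $M$ and preserves $Z$. So the term vanishes if $\s\equiv1$.

Let $\s=\sgn$. We have $M:Z=-\phi S+V$, where $V$ is an average of $m$ bounded, centered, independent variables. Thus $V$ contributes $O(1/m)$. The variables $\phi/\sqrt m$ and $\sqrt mS$ are uncorrelated, so they converge jointly to independent centered Gaussians. As $Q/m\to3$, we get $\sqrt m\,\E[|\phi|S/|M|]\to0$.

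It remains to estimate $\E[\delta_0(\phi)\sqrt Q\,S]$. Let $\phi_1$ be the part of $\phi$ from one block. Its characteristic function is the product of Bessel functions $J_0(as)J_0(bs)^3$, bounded in modulus by $(1+cs^2)^{-1/4}$. Let $X$ be either $mS$ or $Q-\E Q$. It is a sum of $m$ bounded centered block variables $X_i$, unchanged by adding $\pi$ to the phases. So $\E[X_1e^{\mathrm is\phi_1}]=O(s^2)$. Writing $\delta_0(\phi)=\frac1{2\pi}\int e^{\mathrm is\phi}ds$ and expanding, we find
\[
\E[\delta_0(\phi)X]=O(m^{-1/2}),\qquad \E[\delta_0(\phi)X^2]=O(m^{1/2}).
\]
Since $|\sqrt Q-\sqrt{3m}|\le|Q-\E Q|/\sqrt{3m}$, the Cauchy--Schwarz inequality gives $\E[\delta_0(\phi)\sqrt Q\,S]=O(1/m)$.
\end{proof}

\section{Transitions between the patterns}\label{trans}

From now on $m$ and $\Psi$ are fixed. For $\gamma_1$ we call $I$ the \emph{old} family and $J$ the \emph{new} one. For $\gamma_2$ we exchange the names. In both cases we now write $a$ for the old amplitude and $b$ for the new one, so that
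\[
G:=g_\old-g_\new>0.
\]
Given $0<\delta<\min G$, let $\omega_j=1$ for old $j$ and $\omega_j=1+\kappa\delta$ for new $j$. We consider functions of $(y,\tau)\in\R^d\times\R$ that are $2\pi$-periodic in each $\theta_j=\omega_j\xi_j\cdot y$, that is, functions on a flat cylinder $\T^d\times\R$.

The linearization of \eqref{model} at a piecewise smooth solution $u$ is $\Delta-\kappa\B$, acting on continuous piecewise smooth functions. Here $\Delta$ is distributional and
\[
\B w=\N_M(u,D^2u):D^2w+\frac{[\N]}{|\nabla u|}\,w\,dS,
\]
where $dS$ is the area measure on $\{u=0\}$ and $[\N]$ is the jump of $\N$ from the negative to the positive side. The jump of the second normal derivative of $u$ is $\kappa[\N]$. So the first derivatives of $u$ are in the kernel, and by homogeneity so is $u$.

\begin{prop}\label{hetero}
There is $\delta>0$ such that the following holds for all small $\kappa>0$. Equation \eqref{model} has two $C^1$, piecewise smooth solutions, the \emph{patterns}
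\[
V_I=e^{-\mu_I\tau}\psi_I\big((\xi_j\cdot y)_{j\in I}\big),\qquad V_J=e^{-\mu_J\tau}\psi_J\big((\xi_j\cdot y)_{j\in J}\big).
\]
Each $\mu$ is close to $1$, each $\psi$ is periodic and $C^1$-close to the sum of the cosines of its variables, and neither depends on $\gamma$. For each $\gamma\in\{\gamma_1,\gamma_2\}$ there are a $C^1$, piecewise smooth solution $u$ on the cylinder, a weight $W(\tau)$ and $\sigma>0$ such that, with constants depending on $\kappa$:
\begin{itemize}
\item[(i)] $|u|+|\nabla u|\approx|D^2u|\approx W$, and all derivatives of $u$ are $O(W)$.
\item[(ii)] For large $\pm\tau$ we have $u=V_\pm[v_\pm]$, with frames independent of $\tau$, and $v_\pm$ and all its derivatives are $O(e^{-\sigma|\tau|})$. Up to positive factors, $V_-=V_\old$ and $V_+=V_\new((1+\kappa\delta)\,\cdot)$.
\item[(iii)] If $f$ is piecewise smooth with all derivatives $O(We^{-\sigma|\tau|})$, then $(\Delta-\kappa\B)w=f$ has a solution with the same bounds, depending linearly and continuously on $f$.
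\end{itemize}
\end{prop}

\begin{proof}
Below, $o(1)$ refers to $\kappa\to0$ and is uniform in $\tau$.

\step{Step 1: The averaged system and the choice of $\delta$.}
In the time $s=\kappa\tau$, and after removing the factor $e^{-\tau}$, the averaged system is
\begin{equation}\label{ode}
\dot a=-g_\old\,a,\qquad \dot b=-(\delta+g_\new)\,b,\qquad a(0)=b(0)=1.
\end{equation}
The quantity $\varsigma=\log(b/a)$ satisfies $\dot\varsigma=G-\delta$, so it increases from $-\infty$ to $\infty$.

For $z\in\mathbb C^d$ put $\Pi z=\operatorname{Re}\sum z_je^{\mathrm i\theta_j}$. Define a real linear map $\mathsf A=\mathsf A(a,b)$ by
\[
(\mathsf Az)_j=\E\big[\big(\s'(\phi)|M|w+\N_M(\phi,M):D^2w\big)e^{-\mathrm i\theta_j}\big],\qquad w=e^{-\tau}\Pi z,
\]
evaluated at $\tau=0$ and $\kappa=0$. With $\mathsf P$ the projection on the new coordinates, set
\[
\mathsf B=\frac{a^2g_\old+b^2(\delta+g_\new)}{a^2+b^2}-\delta\mathsf P-\mathsf A ,
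\]
which we evaluate along \eqref{ode}.

If $a=0$, the coefficients in $\mathsf A$ do not depend on the old phases. So $\mathsf A$ preserves the old and the new subspace, and acts on each old coordinate as a complex scalar. This scalar is real by the symmetry $\theta\mapsto-\theta$, and equals $g_\old$ by \eqref{g}. Therefore, at $\varsigma=+\infty$,
\begin{equation}\label{ends}
\mathsf B=-(G-\delta)\ \text{ on the old subspace},\qquad \mathsf B=g_\new-\mathsf A\ \text{ on the new one}.
\end{equation}
The second block does not depend on $\delta$, and it annihilates $(1,\dots,1)$ by homogeneity. At $\varsigma=-\infty$ the blocks are $g_\old-\mathsf A$ and $G-\delta$.

We want (D2) to apply to $\mathsf B$. Allow any $\delta\in(-\infty,\min G)$ and write $\dot z=\mathsf Bz$ as $dz/d\varsigma=(G-\delta)^{-1}\mathsf Bz$. By \eqref{ends} and (D1), the spaces $E_\pm$ have constant dimension and are analytic in $\delta$. As $\delta\to-\infty$ the coefficient converges uniformly to $\mathsf P-b^2/(a^2+b^2)$. For this limit, the old coordinates decay like $e^{-\varsigma}$ at $+\infty$ and the new ones like $e^{\varsigma}$ at $-\infty$. By (D1), $E_++E_-=\mathbb C^d$ for very negative $\delta$. By analyticity this holds outside a discrete set. We fix $\delta\in(0,\min G)$ for which it holds for both values of $\gamma$.

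\step{Step 2: A decomposition.}
For $\nu\in\mathbb Z^d$ we have $|\sum\nu_j\xi_j|^2\in|\nu|^2+2\gamma\mathbb Z$. As $\gamma$ is irrational, this equals $1$ only if $|\nu|=1$. So there is $\eta\in(0,1/4)$ such that, for small $\kappa$, the length of every other frequency of the cross section differs from $1$ by more than $3\eta$.

Fix $\varphi\in C_c^\infty(\R)$ with integral one. Let $\varphi_j=e^{-\omega_j\tau}\varphi$ and $\hat w_j(\tau)=\E[we^{-\mathrm i\theta_j}]$. Define
\[
z_j[w]=\varphi_j*(\hat w_j-\omega_j^{-1}\hat w_j'),\qquad (\PP f)_j=\omega_j^{-1}\varphi_j*\hat f_j .
\]
Call a function \emph{tempered} if its local norms are $O(e^{-\tau+\eta|\tau|})$. If $w$ is tempered, $f=\Delta w$ and $z=z[w]$, then
\begin{equation}\label{dec}
z'+\omega z=-\PP f,\qquad w=\Pi z+\G f,
\end{equation}
where $\omega=\operatorname{diag}(\omega_j)$ and $\G$ is a convolution operator. Indeed, on functions $e^{\varkappa\tau+\mathrm i\nu\cdot\theta}$ with $|\operatorname{Re}\varkappa+1|\le3\eta$, the symbol of $\Delta$ vanishes only for $e^{-\omega_j\tau\pm\mathrm i\theta_j}$. These zeros are simple, and the symbol of $w\mapsto w-\Pi z[w]$ vanishes there too. The symbol of $\G$ is the quotient. We have
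\begin{equation}\label{lap}
\Delta(\Pi z+\G f)=f+\Pi(\partial_\tau-\omega)(z'+\omega z+\PP f)
\end{equation}
for all $z$ and $f$. The kernel of $\G$ has the Newtonian singularity and is $O(e^{-\tau-2\eta|\tau|})$, with its derivatives, at infinity.

Fix $q=4(d+1)$. For $\tau_0\in\R$ let $[w]_{\tau_0}$ be the supremum over $\tau$ of $e^{\tau-\tau_0-\eta|\tau-\tau_0|}$ times the $W^{2,q}$ norm of $w$ on $\T^d\times(\tau-1,\tau+1)$. For sources use $L^q$ instead. By \eqref{dec} and the Calder\'on--Zygmund estimates,
\begin{equation}\label{basic}
[w-w_0]_{\tau_0}\le C[\Delta w]_{\tau_0},\qquad w_0=\Pi\big(e^{-\omega(\tau-\tau_0)}z(\tau_0)\big).
\end{equation}
By \eqref{lap}, both $\Delta w$ and $z(\tau_0)$ can be prescribed.

\step{Step 3: Existence.}
Call a function \emph{symmetric} if it is invariant under $\theta\mapsto-\theta$, under permutations of the blocks, and under permutations of $\xi_1,\xi_2,\xi_3$ in each block. These maps are isometries. For a symmetric function, $z$ reduces to a real pair $(a,b)$. We seek a symmetric tempered solution with $a(0)=b(0)=1$.

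If $\s(u)$ is replaced by a given symmetric function bounded by $1$, then \eqref{basic} gives a unique solution by contraction, with $[u]_0\le C$. This settles the case $\s\equiv1$. Otherwise replace $\sgn u$ by $\tanh(lu)$, and apply the Schauder--Tychonoff theorem on $\{[u]_0\le C\}$ with the topology of locally uniform convergence. Then let $l\to\infty$. The interior $W^{2,q}$ estimate for differences gives both the continuity of the fixed point map and strong convergence where the limit $u$ is nonzero. On $\{u=0\}$ we have $D^2u=0$ a.e. Hence $u$ solves \eqref{model} a.e.

Let $W=(a^2+b^2)^{1/2}$. By \eqref{basic}, $W$ never vanishes and, for every $\tau_0$,
\begin{equation}\label{close}
[u-e^{-(\tau-\tau_0)}\phi]_{\tau_0}\le C\kappa W(\tau_0),
\end{equation}
where $\phi$ has amplitudes $a(\tau_0),b(\tau_0)$. The zero set of $\phi$ is null. So
\begin{equation}\label{source}
\N(u,D^2u)=e^{-(\tau-\tau_0)}\N(\phi,M)+o(W(\tau_0))\quad\text{locally in }L^q.
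\end{equation}
Thus, by \eqref{dec},
\begin{equation}\label{ab}
a'+a=-\kappa g_\old a+o(\kappa)W,\qquad b'+b=-\kappa(\delta+g_\new)b+o(\kappa)W.
\end{equation}
For \eqref{ode}, the direction $a=0$ attracts forward in time and the direction $b=0$ attracts backward. Hence the direction of $(a,b)(\tau)$ stays within $o(1)$ of that of \eqref{ode} at $s=\kappa\tau$, for all $\tau$.

\step{Step 4: The interface is regular.}
By \eqref{source}, $(\partial_\tau+1)\G\N=o(W)$. So \eqref{dec} and \eqref{ab} give
\[
(\partial_\tau+1)u=-\kappa g_\old\phi+\kappa(G-\delta)\,b\sum_{j\ \new}\cos\theta_j+o(\kappa)W .
\]
Near the points \eqref{crit}, $\phi/W$ is small, $|b|\approx W$, and the sum is close to an odd integer. So the right side has modulus at least $c\kappa W$ there. Also $|\phi|+|\nabla\phi|\ge cW\dist(\theta,\{0,\pi\}^d)$ everywhere, and $|\phi|+|\nabla\phi|\ge cW$ away from the points \eqref{crit}. With \eqref{close}, this yields
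\begin{equation}\label{rho}
\rho:=\frac{|\nabla u|}W+\Big(\frac{|u|}W\Big)^{1/2}\ge c\big(\kappa+\dist(\theta,\{0,\pi\}^d)\big).
\end{equation}

At any point $x_0$, consider $u(x_0+\rho x)/(\rho^2W)$, with $\rho$ and $W$ evaluated at $x_0$. Its value and gradient at $0$ are bounded and not both small. By \eqref{close} it differs from a uniformly smooth function, whose Hessian is bounded away from zero, by $O(\kappa\rho^{-1/4})=o(1)$ in $W^{2,q}(B_1)$. Lemma \ref{reg} shows that it is piecewise smooth in a fixed ball, uniformly in $\kappa$ and $x_0$. By interpolation, $D^2u=M+o(W)$ uniformly. This proves (i).

\step{Step 5: Estimates for the linearization.}
We measure functions $w$ and sources $f_0+f_1dS$ by the norms in (S) of $w$, $\rho^2f_0$ and $\rho f_1$, on the balls of radius $c\rho$ rescaled to unit size. We take the supremum over these balls, with the weight in $[\cdot]_{\tau_0}$ or, in Step 7, relative to $We^{-\sigma|\tau|}$.

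By Step 4, $\B$ is bounded uniformly in $\kappa$. Apart from the weight, a source of norm one has mass at most $C\int\rho^{-2}$ on each such ball. By \eqref{rho}, $\rho^{-2}$ is locally integrable uniformly in $\kappa$, so $\PP$ and its $\tau$-derivatives are bounded. The local Newtonian potential of such a source is at most
\[
C+C\sup_{\theta'}\int_{|\theta|\le C}|\theta-\theta'|^{2-d}(\kappa+|\theta|)^{-2}d\theta\le C|\log\kappa| .
\]
Hence (S) and \eqref{lap} give $\|\G\|\le C|\log\kappa|$. Next,
\begin{equation}\label{PB}
\PP\B\big(e^{-(\tau-\tau_0)}\Pi z_0\big)(\tau_0)=\mathsf Az_0+o(|z_0|),\qquad z_0\in\mathbb C^d.
\end{equation}
Indeed, the set $\dist(\theta,\{0,\pi\}^d)<r$ contributes $O(r^{d-2})$. Outside it, the interface converges in $C^1$ and the one-sided Hessians converge uniformly.

Let $w$ be a tempered solution of $\Delta w=\kappa\B w$, and let $z=z[w]$. In the present norms, \eqref{basic} holds with the constant $C|\log\kappa|$. So $w-w_0=o(|z(\tau_0)|)$ for every $\tau_0$. Using \eqref{dec}, \eqref{ab} and \eqref{PB}, we obtain
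\begin{equation}\label{lin}
|w|\le C|z|,\qquad (z/W)'=\kappa\,\mathsf B(\kappa\tau)\,z/W+o(\kappa)|z|/W .
\end{equation}

\step{Step 6: Behavior at the ends.}
We treat $\tau\to+\infty$; the other end is the same. The vectors $z[u]=(a,b)$ and $z[\partial_\tau u]=(a',b')$ are independent at $\tau=0$ by \eqref{ab}. By \eqref{lin} they are independent for all $\tau$. Divided by $W$, they therefore form a fundamental system for a planar linear equation with coefficient $\kappa(\mathsf B+o(1))$. By \eqref{ends} and (D1), a nonzero solution is $O(e^{-c_1\kappa\tau})$, with $c_1>0$ independent of $\kappa$. It is not a multiple of the unit vector $z[u]/W$. So for some $\mu$,
\[
(\partial_\tau+\mu)u=O(We^{-c_1\kappa\tau}).
\]
It follows that $e^{\mu\tau}W$ has a positive limit, that $\mu=1+O(\kappa)$, and that $e^{\mu\tau}u$ converges uniformly at this exponential rate. For old $j$, the only nonzero coordinate of $z[\partial_{\theta_j}u]$ is $\mathrm ia$. By \eqref{lin} and \eqref{ends}, $a/W$ and $\partial_{\theta_j}u/W$ tend to zero. Thus $u$ is asymptotic to a solution $V_+$ that depends only on $\tau$ and the new phases.

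After a dilation and multiplication by a constant, $V_+=e^{-\mu\tau}\psi$, with $\mu$ close to $1$ and $\psi$ symmetric and $W^{2,q}$-close to $\phi_0=\sum_{j\ \new}\cos\theta_j$. We normalize $\psi(0)=\phi_0(0)$, and claim that such a pair $(\mu,\psi)$ is unique. By \eqref{crit}, $R=\phi_0^2+|\nabla\phi_0|^2>0$, so $(\zeta,\beta)=(-\nabla\phi_0,\phi_0)$ is a frame. Write $\psi=\phi_0[v]$, with $v(0)=0$, and evaluate $\Delta\psi+\mu^2\psi=\kappa\N$ at the displaced point. The left side is a smooth map of $(v,\mu)\in W^{2,q}\times\R$ into $L^q$. Its differential at $(0,1)$,
\[
(v,\dot\mu)\mapsto(\Delta+1)(Rv)+2\dot\mu\phi_0,
\]
is an isomorphism from symmetric pairs with $v(0)=0$ onto symmetric functions. The right side has Lipschitz constant $O(\kappa)$, because the sign in it is now fixed. This proves the claim. In particular, the two transitions produce the same two patterns.

The same frame serves for $V_+$, and $u=V_+[v_+]$ with $v_+=O(e^{-c_1\kappa\tau})$. All derivatives of $v_+$ are bounded by Step 4, so by interpolation they are $O(e^{-c_1\kappa\tau/2})$. This gives (ii) with $\sigma=\sigma_0\kappa$, where we fix $\sigma_0<c_1/2$ small enough for (D2).

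\step{Step 7: Proof of (iii).}
Sizes are now relative to $We^{-\sigma|\tau|}$. Let $f$ be a source of norm one, possibly with a surface part. Let $\mathsf B_*=\varphi*\mathsf B(\kappa\,\cdot)$, which is smooth and equals $\mathsf B(\kappa\tau)+o(1)$. By (D2) we can solve
\[
(z/W)'=\kappa\mathsf B_*z/W-\PP f/W
\]
with $z=O(1/\kappa)$, linearly in $f$. Then $z'+z$ and its derivatives are $O(1)$, and $z'+\omega z=-\kappa\mathsf Az-\PP f+o(1)$. Put
\[
F=f+\kappa\B\Pi z,\qquad w=\Pi z+\G F,\qquad \mathsf r=z'+\omega z+\PP F .
\]
We have $F=O(1)$, and $\mathsf r=o(1)$ by \eqref{PB}. The derivatives of $\mathsf r$ are $O(1)$, hence $o(1)$ by interpolation. By \eqref{lap},
\[
(\Delta-\kappa\B)w=f-\kappa\B\G F+\Pi(\partial_\tau-\omega)\mathsf r=f+o(1).
\]
A Neumann series gives an exact right inverse. For piecewise smooth $f$, the higher derivatives are estimated by differentiating along the interface, as in Lemma \ref{reg}.
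\end{proof}

\section{An approximate solution with a dead core}\label{glue}

We fix a small $\kappa$; constants may now depend on it. Let $k>d+3$ and $n\ge k$. Write the points of $\R^{k-1}$ as $x=(x',t,x_*,x'')$, with $x'\in\R^d$ and $t,x_*\in\R$. We must allow first order terms, so let
\begin{equation}\label{MM}
\mathbb M[u]=(D^2u\oplus0)+\mathsf L_x(\nabla u)\in\mathcal S_n,
\end{equation}
where $\mathsf L_x$ is any linear map depending smoothly on $x$.

\begin{prop}\label{approx}
Near the origin there is $u\in C^{1,1}$, zero for $t\ge0$ and piecewise smooth for $t<0$, such that the following hold in $\{t<0\}$ for some positive $h(t)$ and $W(t)$.
\begin{itemize}
\item[(a)] $h\le|t|\le h^{2/3}$, $W=O(|t|^\infty)$, and $D^lu=O(Wh^{-l})$ for every $l$.
\item[(b)] $|\mathbb M[u]|\approx Wh^{-2}$, $|u|+h|\nabla u|\ge cW$, and $|\nabla u|\ge cW$. Also $|\nabla_{x''}u|\le Ch^{1/2}|\nabla u|$.
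\item[(c)] $\tr\mathbb M[u]-\kappa\N(u,\mathbb M[u])=\varepsilon\,|\mathbb M[u]|$, where $\varepsilon$ is piecewise smooth and is $O(|t|^\infty)$ with all its derivatives.
\item[(d)] The hypersurface $\{u=0,\ t<0\}$ has infinite area near every point of $\{t=0\}$.
\end{itemize}
\end{prop}

\begin{proof}
We take $u=e^{x_*}\tilde u$. The exponential factor will remove the critical points. The matrix $e^{-x_*}\mathbb M[u]$ is $D^2\tilde u\oplus0$ plus terms linear in $(\tilde u,\nabla\tilde u)$.

Let $\bar u$ be a function on the cylinder, with weight $W$ and frame $(\zeta,\beta)$. Given a scale $h$ and a height $t_0$, and after a rotation of $x'$, put $Y=(y,\tau)=(x',t-t_0)/h$. For $v=v(x,Y)$ define $\tilde u$ by
\begin{equation}\label{two}
\tilde u\big(x+hv\,\zeta(Y)\big)=\big(1+\beta(Y)v\big)\bar u(Y).
\end{equation}
Let $\mathcal T_h(v)$ be $h^2e^{-x_*}W^{-1}$ times the left side of (c), evaluated at the displaced point. By the chain rule it depends smoothly on $h$, $x$ and $(\nabla_Y+h\nabla_x)^lv$, $l\le2$, as long as the Hessian stays away from zero. It is piecewise smooth in $Y$, with the fixed interface $\{\bar u=0\}$. We treat $x$ and $Y$ as independent variables. Then $\mathcal T_0(v)$ is the normalized error in \eqref{model} for $\bar u[v(x,\cdot)]$. The estimates in Steps 1 and 2 include all derivatives in $x$ and $Y$.

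Suppose that $u_0=\bar u[v_0]$ solves \eqref{model}, and let $\mathcal L=D\mathcal T_0(v_0)$. A variation $v$ changes $u_0$, at the displaced point, by $w=(\beta\bar u-\zeta\cdot\nabla u_0)v$. The factor in front of $v$ is comparable to $W$. It satisfies the jump condition of $\Delta-\kappa\B$, because $\nabla u_0$ does. So $w$ satisfies this condition exactly when $v\in C^1$, and then $\mathcal Lv=W^{-1}(\Delta-\kappa\B)w$.

\step{Step 1: Correcting a pattern.}
Let $\bar u$ be a pattern, $W=e^{-\mu\tau}$, $v_0=0$ and $L=\log^2h$. The coefficients of $\mathcal L$ are bounded and independent of $\tau$. Up to a positive factor, its principal part is within $O(\kappa)$ of $\Delta$. Replacing $\partial_\tau$ by $\varkappa\in\mathbb C$ gives an analytic family of Fredholm operators $H^2\to L^2$ on the torus. For $|\operatorname{Re}\varkappa|\le1$ and large $|\operatorname{Im}\varkappa|$ they are invertible, with the same bounds as $\Delta+\varkappa^2$. So the inverse has finitely many poles in this strip, and is $O(L^C)$ on the line $\operatorname{Re}\varkappa=1/L$. By Plancherel's theorem and local regularity, we can solve $\mathcal Lv=f$ on $|\tau|\le3L$ with a loss of a factor $L^C$.

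Start from $v=0$, where $\mathcal T_h(0)=O(h)$, and repeatedly subtract from $v$ a solution of $\mathcal Lv'=\mathcal T_h(v)$. Each step multiplies the error by $O(hL^C)$. Let the number of steps tend to infinity slowly enough as $h\to0$, and cut off in $\tau$. We obtain
\begin{equation}\label{pat}
v=O(h^{1/2})\ \text{ for all }\tau,\qquad \mathcal T_h(v)=O(h^\infty)\ \text{ for }|\tau|\le2L.
\end{equation}

\step{Step 2: Correcting a transition.}
Let $u_0$ be a solution from Proposition \ref{hetero}. By (i), (ii) and a partition of unity, it has a frame and a weight that agree with those of $V_\pm$ at the ends. Cutting off $v_\pm$ far out gives a function $\bar u$ equal to $V_\pm$ at the ends. Then $u_0=\bar u[v_0]$, with $v_0$ small and $O(e^{-\sigma|\tau|})$.

Let $\mathcal T_h^\pm$ be the operators for $V_\pm$, and let $v^\pm=O(h^{1/2})$ be any corrections given by Step 1. Let $\chi_\pm(\tau)$ equal $1$ near $\pm\infty$ and be supported where $\bar u$, its frame and its weight are those of $V_\pm$. Put
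\[
v=v_0+\chi_-v^-+\chi_+v^++w,\qquad f(w)=\mathcal T_h(v)-\sum_\pm\chi_\pm\mathcal T_h^\pm(v^\pm).
\]
Since $\mathcal T_0(v_0)=\mathcal T_0^\pm(0)=0$, at the ends we have
\[
f(0)=\int_0^1\big[D\mathcal T_h^\pm(v^\pm+rv_0)-D\mathcal T_0^\pm(rv_0)\big]v_0\,dr.
\]
Hence $f(0)=O(h^{1/2}e^{-\sigma|\tau|})$ on the whole cylinder. We iterate as in Step 1, using Proposition \ref{hetero}(iii), and gain a factor $h^{1/2}$ at each step. This gives $w=O(h^{1/2}e^{-\sigma|\tau|})$ with $f(w)=O(h^\infty)$. Finally we cut off $v_0+w$ between $|\tau|=L/5$ and $|\tau|=L/4$. The cost is $e^{-\sigma L/5}=O(h^\infty)$, and now $v=v^\pm$ for $\pm\tau\ge L/4$.

\step{Step 3: Gluing.}
For large $j$ put
\[
h_j=(1+\kappa\delta)^{-j},\qquad L_j=\log^2h_j,\qquad t_j=-\sum_{i\ge j}h_iL_i .
\]
On $[t_j,t_{j+1}]$ place the patterns $V_I$ and $V_J$ alternately, at scale $h_j$ and corrected as in \eqref{pat}. At $t_{j+1}$ insert the corrected transition to the next pattern. Both families are orthonormal, so a rotation of $x'$ and a positive factor make the incoming end of each transition coincide with the outgoing end of the previous one. This defines $\tilde u$ for $t<0$, and we set $h=h_j$ on $[t_j,t_{j+1})$.

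There $|t|\approx h_jL_j$, and the amplitude satisfies $W\le C^j\exp(-\frac12\sum_{i<j}L_i)=O(h_j^\infty)$. This gives (a), and allows the extension by zero.

The first two estimates in (b) follow from Proposition \ref{hetero}(i), and then (c) follows from Steps 1 and 2. Differentiating \eqref{two} shows that $\partial_{x_*}\tilde u$ and $\nabla_{x''}\tilde u$ are $O(h^{1/2}W)$. So $\partial_{x_*}u=u+O(h^{1/2}W)$, which gives the rest of (b). Finally, the zero set in the $j$-th layer has area at least $cL_j$ per unit cross section. This proves (d).
\end{proof}

\section{Recovering a point from eigenvalues}\label{read}

Let $d'=d+2$, $k=60d'$ and $n\ge k^2$. We call the $k(k-1)$ vectors $\alpha=e_i\pm e_j\in\R^k$, $i<j$, \emph{roots}, and $i,j$ the \emph{indices} of $\alpha$. Fix a unit vector $s^0$ with $s_1^0>\dots>s_k^0>0$. For $s$ near $s^0$ and $p\in\R^k$, the \emph{labels} of $(s,p)$ are the numbers
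\[
\mathsf e_\alpha(s,p)=\frac{\alpha\cdot p}{\alpha\cdot s}.
\]
We say that $M\in\mathcal S_n$ \emph{carries} $(s,p)$ if its eigenvalues consist of these labels, $n-k^2$ zeros, and $k$ arbitrary numbers.

\begin{lem}\label{reading}
There is a subspace $E\perp s^0$ of dimension $d'$ with the following property. For every $C_0>1$ there are $\epsilon_0>0$ and an invariant map $\mathcal R:\mathcal S_n\to\R^k\times\R^k$, smooth and bounded with all its derivatives, such that $\mathcal R(M)=(s,p)$ whenever $M$ carries $(s,p)$ and
\[
|s|=1,\quad |s-s^0|\le\epsilon_0,\quad C_0^{-1}\le|p|\le C_0,\quad \dist(p,E)\le\epsilon_0|p| .
\]
Moreover, for every $p\in E\setminus\{0\}$ more than $k$ labels of $(s^0,p)$ are nonzero.
\end{lem}

\begin{proof}
Parametrize $E$ by $p_i=w_i\cdot\mathsf c$, $\mathsf c\in\R^{d'}$, with the vectors $w_i$ generic subject to $\sum s_i^0w_i=0$. Any $k-1$ of them are unconstrained. Each of the finitely many genericity conditions below says that a nonzero polynomial in fewer than $k$ of the $w_i$ does not vanish. In Steps 1--3 we take $s=s^0$.

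\step{Step 1: Few labels coincide.}
Let $p\in E\setminus\{0\}$. A coincidence $\mathsf e_\alpha=\mathsf e_{\alpha'}$, $\alpha\ne\alpha'$, is a linear equation for $p$ in which every index of $\alpha$ and $\alpha'$ has a nonzero coefficient. Select coincidences one at a time, each involving an index not used before. The selected equations are independent, so by genericity there are fewer than $d'$ of them. Hence all coincidences have their indices in a set $S$ with $|S|\le4d'$. This also proves the last assertion of the lemma.

\step{Step 2: The eigenvalues determine $p$.}
Suppose that $M$ carries $(s^0,p)$ and $(s^0,p')$, with $p,p'\in E\setminus\{0\}$. Matching the two lists gives at least $k(k-2)$ equations $\mathsf e_\alpha(p)=\mathsf e_{\alpha'}(p')$, and each index occurs in at most $4k$ of them. So we can select $3d'$ equations with disjoint sets of indices.

If $2d'$ of these have $\alpha\ne\alpha'$, then by genericity $p=p'=0$. Indeed, distinct roots are independent, so the coefficients of $(\mathsf c,\mathsf c')$ in each such equation can be prescribed freely through the $w_i$. Therefore $d'$ of them have $\alpha=\alpha'$, and these give $p=p'$.

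\step{Step 3: The simple labels give an immersion.}
Fix $p\in E\setminus\{0\}$ and $k$ additional numbers. Call a root \emph{good} if its label differs from the other labels and from these numbers, and \emph{bad} otherwise. Apart from roots with both indices in $S$, at most $k$ are bad. Let $(\dot s,\dot p)$, with $\dot s\perp s^0$, be a variation under which all good labels are stationary. We show that it vanishes.

Put $z_i=(s_i,p_i)\in\R^2$. The label of $e_i\pm e_j$ is the slope of $z_i\pm z_j$. So for a good root, $\dot z_i\pm\dot z_j$ is a multiple of $z_i\pm z_j$. Call $i,j$ \emph{linked} if both roots $e_i\pm e_j$ are good. If $i,j,l$ are pairwise linked, the four triangles with vertices $z_i,\pm z_j,\pm z_l$ are nondegenerate and keep the directions of their sides. Hence all six multiples equal one number $\vartheta$, and $\dot z=\vartheta z$ at these three indices.

Call $i\notin S$ \emph{typical} if it occurs in at most $k/10$ bad roots. At least $k-4d'-20$ indices are typical. Any two of them are both linked to a third. It follows that $\dot z_i=\vartheta z_i$ for all typical $i$, with a common $\vartheta$. Any other index $i$ is joined to typical indices by at least $2(k-4d'-20)-k\ge2$ good roots. Then $\dot z_i-\vartheta z_i$ is parallel to two different directions, so it is zero. Finally, $\dot s\perp s^0$ gives $\vartheta=0$.

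\step{Step 4: Construction of $\mathcal R$.}
Remove the $n-k^2$ zeros, and view the spectrum as a point in the compact space of unordered $k^2$-tuples in $\R\cup\{\infty\}$. The functions
\[
\tr f(M)-(n-k^2)f(0),\qquad f\in C_c^\infty(\R),
\]
generate the topology of this space. As functions on $\mathcal S_n$ they are invariant, with bounded derivatives of all orders.

The spectra carrying some $(s^0,p)$ with $p\in E$ and $(2C_0)^{-1}\le|p|\le2C_0$ form a compact set. Fix one of them. Every nearby spectrum has exactly one element near each good label, and this element is given by one of the functions above. Suppose that the nearby spectrum carries $(s',p')$ as in the statement, with $\epsilon_0$ small. By Step 2 and compactness, $(s',p')$ is close to $(s^0,p)$. So these elements are the corresponding labels of $(s',p')$. By Step 3, $(s',p')$ is a smooth function of them. We patch finitely many such local maps, using a partition of unity made of smooth functions of the same traces.
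\end{proof}

\section{Proofs of Theorems \ref{T1} and \ref{T2}}\label{proofs}

Let $n_0=k^2$. Take $\kappa$ so small that Proposition \ref{hetero} holds and $\lambda\le1-2\kappa<1+2\kappa\le\Lambda$. We use $\s=\sgn$ for Theorem \ref{T1} and $\s\equiv1$ for Theorem \ref{T2}.

\step{Step 1: The function $U$.}
Let $x=\varpi(s)$ be a stereographic chart of the unit sphere of $\R^k$ centered at $s^0$, extended to be constant along rays. Choose its axes so that the directions $(x',t,x_*)$ correspond to $E$ at $s^0$. Write $\R^n=\R^{k\times k}\times\R^{n-k^2}$. Near $\operatorname{diag}(s^0)$, the ordered singular values $s(X)$ of the first component form an analytic submersion. For a function $u(x)$ set
\[
U(X)=u\big(\varpi(s(X))\big).
\]

By invariance and scaling, it suffices to compute $D^2U$ at $X=\operatorname{diag}(s)$, $|s|=1$. There $\nabla U=P:=\operatorname{diag}(p)$, with $p=\nabla(u\circ\varpi)(s)$. Differentiating $\nabla U(OXO')=O\nabla U(X)O'$ in the orthogonal matrices $O,O'$ gives
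\[
D^2U[AX+XA']=AP+PA'
\]
for skew-symmetric $A,A'$. Take $A=e_i\otimes e_j-e_j\otimes e_i$ and $A'=\pm A$. We find that the off-diagonal matrices are spanned by fixed eigenvectors of $D^2U$, with eigenvalues $\mathsf e_\alpha(s,p)$. On the diagonal matrices, $D^2U=D^2(u\circ\varpi)$. Thus $D^2U$ carries $(s,p)$.

Since the chart is conformal, $D^2U$ is orthogonally conjugate to a positive multiple of a matrix of the form \eqref{MM}, with $\mathsf L_x$ independent of $u$. We take $u$ from Proposition \ref{approx} for this $\mathsf L_x$. For $t<0$ and $M=D^2U$ we then have
\begin{equation}\label{data}
\tr M-\kappa\N(U,M)=\varepsilon(x)|M|,\qquad |p|\ge c|t|^3|M|,
\end{equation}
and $\dist(p,E)/|p|\to0$ as $x\to0$.

\step{Step 2: The error as a function of the Hessian.}
Let $\varrho(M)$ be the $(k+1)$-th largest modulus of an eigenvalue of $M$. By the last assertion of Lemma \ref{reading} and compactness, $\varrho(D^2U)\approx|p|$ near $x=0$. We need a smooth substitute for $\varrho$. Let $\psi_0$ be smooth and nondecreasing, equal to $0$ below $k+\frac13$ and to $1$ above $k+\frac23$. Put
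\[
\mathsf w(M)=-\frac d{dr}\Big|_{r=1}\psi_0\Big(\tr\frac{M^2}{r^2+M^2}\Big).
\]
Then $\mathsf w\ge0$ has bounded derivatives, and $\mathsf w(M/r)\neq0$ only if $r\approx\varrho(M)$. If $\varrho(M)>0$, then $\int_0^\infty\mathsf w(M/r)\,dr/r=1$. Choose $C_0$ so that $\mathsf w(D^2U/r)\ne0$ implies $C_0^{-1}\le|p|/r\le C_0$, and take $\mathcal R$ from Lemma \ref{reading}. We compose its first component with a smooth, compactly supported map equal to $\varpi$ near $s^0$, and write the result as $\mathcal R(M/r)=(x_r,p_r)$. Let $t_r$ be the $t$-coordinate of $x_r$.

If $\s\equiv1$, put $\mathcal E(x,p)=\varepsilon(x)$. If $\s=\sgn$, the interface is uniformly smooth at scale $h$. So the restrictions of $\varepsilon$ to $\{\pm u>0\}$ have smooth extensions $\varepsilon_\pm$ to $\{t<0\}$, which are $O(|t|^\infty)$ with all derivatives. The field $p(x)/|p(x)|$ has gradient $O(h^{-2})$. Mollifying twice this field, we get a smooth field $\nu(x)$ with $\nu\cdot p(x)\ge|p(x)|$, whose derivatives are bounded by powers of $1/|t|$. Let $\psi_1$ be smooth, equal to $0$ below $0$ and to $1$ above $C_0^{-1}$. Put
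\[
\mathcal E(x,p)=\varepsilon_+(x)\psi_1(\nu(x)\cdot p)-\varepsilon_-(x)\psi_1(-\nu(x)\cdot p).
\]
In both cases we extend $\mathcal E$ by zero to $t\ge0$. With $\chi$ smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and with $r_0$ small, define
\[
\Theta(M)=|M|\int_0^\infty\mathsf w(M/r)\,\mathcal E(x_r,p_r)\,\chi\Big(\frac{|x_r|}{r_0}\Big)\chi\Big(\frac{t_r^4|M|}r\Big)\frac{dr}r .
\]

This function is homogeneous and invariant. For $|M|=1$, on the support of the integrand we have $|t_r|\le2r_0$ and $t_r^4\le2r\le C\varrho(M)$. So each derivative in $M$ costs at most a power of $1/|t_r|$, while $\mathcal E$ vanishes to infinite order at $t=0$. Therefore, for all $l$ and $K$,
\[
|D^l\Theta(M)|\le C_{l,K}\min\{r_0,\varrho(M)\}^K,\qquad |M|=1.
\]
Thus $\Theta$ is smooth away from $0$, including at the matrices with $\varrho(M)=0$, and $\|\Theta\|\le\kappa/2$ for small $r_0$. By Lemma \ref{adm},
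\[
\F^-(M):=\tr M-\kappa\big(|M|+\Psi(M)\big)-\Theta(M)
\]
is of Pucci type with constants $\lambda,\Lambda$. Since $\Psi$ is odd,
\[
\F^+(M)=\tr M-\kappa\big(-|M|+\Psi(M)\big)+\Theta(-M).
\]

\step{Step 3: Conclusion.}
Let $\Omega$ be a small ball centered at $(\operatorname{diag}(s^0),0)$, and let $\Sigma$ be the preimage of $\{t=0\}$. For $M=\pm D^2U$, Lemma \ref{reading} gives $(x_r,p_r)=(x,\pm p/r)$ whenever $\mathsf w(M/r)\neq0$. By \eqref{data}, both cutoffs in $\Theta$ equal $1$ there.

If $\s\equiv1$, we get $\Theta(D^2U)=\varepsilon|D^2U|$, and so $\F^-(D^2U)=0$. The function $U$ is smooth by Proposition \ref{approx}(a). This proves Theorem \ref{T2}.

If $\s=\sgn$, we get $\Theta(\pm D^2U)=\pm\varepsilon|D^2U|$ in $\{\pm U>0\}$. These are the first two equations in \eqref{P}. Since $\F^-\le\F^+$ and $D^2U=0$ a.e. on $\{U=0\}$, the inequalities in \eqref{P} hold a.e. As $U\in C^{1,1}$, they hold in the viscosity sense, by Bony's maximum principle \cite{Li}.

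Statement (i) holds by construction. In $\{t<0\}$ we have $\nabla U\ne0$, so every zero there is a regular point of $\Gamma$. Proposition \ref{approx}(d) now gives (iii), and shows that $\Sigma\cap\Omega\subset\Gamma$. Since $\nabla U=0$ on $\Sigma$, we obtain (ii). This proves Theorem \ref{T1}. \qed

\section{Appendix}

\begin{lem}\label{reg}
Given $C_0$, there are $r_1,\epsilon_1>0$ with the following property. Let $u$ solve \eqref{model} a.e. in $B_1\subset\R^{d+1}$, with $\kappa\le\epsilon_1$. Suppose that $\|u-u_0\|_{W^{2,q}}\le\epsilon_1$, where $q=4(d+1)$ and
\[
\|u_0\|_{C^3}\le C_0,\qquad |u_0(0)|+|\nabla u_0(0)|\ge C_0^{-1},\qquad |D^2u_0(0)|\ge C_0^{-1}.
\]
Then $u$ is piecewise smooth in $B_{r_1}$. The bounds on its derivatives and on the interface are independent of $u$ and $\kappa$.
\end{lem}

\begin{proof}
Suppose that $\s=\sgn$ and $|\nabla u_0(0)|\ge(2C_0)^{-1}$. After a rotation, $\partial_1u\ge c$ in a small ball. We use the partial hodograph transform, as in \cite{KNS}: put $y=(u,x_2,\dots,x_{d+1})$ and $x_1=w(y)$. Then $w\in W^{2,q}$, and $D^2u$ is an invertible linear function of $D^2w$, with coefficients smooth in $\nabla w$. The equation for $w$ depends on $y$ only through $\sgn y_1$.

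A difference quotient of $w$ in $y'=(y_2,\dots,y_{d+1})$ therefore solves a linear equation. Its principal coefficients are uniformly close to a constant elliptic matrix, and its first order coefficients are bounded by $C|D^2w|\in L^q$. The Calder\'on--Zygmund estimates give $\nabla_{y'}w\in W^{2,q}\subset C^{1,1/2}$. The equation is strictly monotone in $w_{11}$, so $w_{11}$ is $C^{1/2}$ on each side of $\{y_1=0\}$. By interpolation $D^2u$ is uniformly close to $D^2u_0$. So it stays away from zero, and the equation is smooth on each side.

Differentiating once more in $y'$ gives a linear equation with the same principal part and right side in $L^{q/2}$. Since $q/2>d+1$, the function $\nabla D^2_{y'}w$ is bounded, and by the equation so is $\nabla_{y'}w_{11}$. By induction, every $y'$-derivative of $w$ solves such an equation with bounded right side, and so belongs to $W^{2,q}$. The remaining derivatives are recovered on each side from the equation.

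In the other cases $\s(u)$ is constant near the origin. The same argument then applies to $u$ itself, in all directions.
\end{proof}

\end{document}
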